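# The blow-up rate of the two-dimensional harmonic map flow into symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that at every finite-time singularity of the harmonic map flow from a surface into a closed locally symmetric space, the energy concentrates within distance $O\big((T-t)/\sqrt{|\log(T-t)|}\big)$ of the singular point. The limit map is Lipschitz and $W^{2,2}$. No symmetry, smallness or restriction on the bubble tree is assumed. The power of $T-t$ is optimal, and the result is new already for the target $S^2$. We also prove Topping's continuity conjecture for all closed homogeneous targets.

## 1. Introduction

Let $\Sigma$ be a Riemannian surface and $N$ a closed Riemannian manifold. Let $u:\Sigma\times[0,T)\to N$, with $T<\infty$, be a smooth solution of $\partial_tu=\tau(u)$. Write $E(u,U)=\frac12\int_U|du|^2$. We assume
$$\sup_tE(u(t),\Sigma)<\infty,\qquad \int_0^T\!\!\int_\Sigma|\partial_tu|^2<\infty,$$
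which is automatic if $\Sigma$ is closed.

By Struwe [St1], $u$ extends smoothly to time $T$ away from finitely many points. The limit $u_T$ is the *body map*. At a singular point $x_0$ the flow loses the energy
$$m_0=\lim_{r\to0}\lim_{t\to T}E(u(t),B_r(x_0))>0 .$$
The size of the singular region is measured by the *outer energy scale* of [SW],
$$\lambda_{\varepsilon,R}(t)=\inf\Big\{\lambda\ge0:\ \sup_{\lambda<r<R}E\big(u(t),B_r(x_0)\setminus B_{r/2}(x_0)\big)<\varepsilon\Big\}.$$
We ask how fast this scale must shrink and how regular $u_T$ must be.

### Previous results

* **General targets.** Topping [T] proved $\lambda=o(\sqrt{T-t})$. He constructed a smooth target for which $u_T$ is discontinuous and the exponent $\frac12$ cannot be improved. He conjectured that $u_T$ is continuous if $N$ is real analytic. Rupflin, Waldron and Woodward [RWW] proved this when only one bubble forms at the point.
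* **The target $S^2$.** Waldron [W2] proved that $u_T$ is continuous, with a logarithmic modulus. He used a weighted Łojasiewicz inequality with exponent below $2$, and noted that this does not give Hölder continuity. Hölder continuity would follow from any *strict type-II* bound $\lambda=O((T-t)^{1/2+\epsilon})$, by [W1].
* **Equivariant flows into $S^2$.** Angenent, Hulshof and Matano [AHM] proved $\lambda=o(T-t)$.
* **Almost-holomorphic flows** into Kähler manifolds of nonnegative holomorphic bisectional curvature. Song and Waldron [SW] proved $\lambda=O(T-t)$. He, Li and Song [HLS] improved this to $O((T-t)/\sqrt{|\log(T-t)|})$ and showed $u_T\in W^{2,2}$.
* **Examples.** Flows into $S^2$ with $\lambda\sim(T-t)/|\log(T-t)|^2$ were constructed in [RS] and [DPW].

To my knowledge, for general data neither a strict type-II bound nor Hölder continuity of $u_T$ was known, even for $N=S^2$.

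### New results

**Theorem A.** *Let $N$ be locally symmetric, for example a round sphere, a Grassmannian, or a compact Lie group with a bi-invariant metric. Let $x_0$ be a singular point, and put $\ell(t)=(T-t)/\sqrt{|\log(T-t)|}$.*

1. *There is $C$ such that $\liminf_{t\to T}E(u(t),B_{K\ell(t)}(x_0))\ge m_0-C/K$ for all $K\ge1$. Consequently, for every $\varepsilon>0$ and all small $R$,*
$$\lambda_{\varepsilon,R}(t)=O\Big(\frac{T-t}{\sqrt{|\log(T-t)|}}\Big).$$
2. *Near $x_0$, the body map $u_T$ is Lipschitz and belongs to $W^{2,2}$.*
3. *For small $R$, $\int_t^T\!\int_{B_R(x_0)}|\partial_tu|^2=O(T-t)$.*

**Theorem B.** *Let $N$ be Riemannian homogeneous. Then $u_T$ extends continuously to each singular point $x_0$. Moreover, for each $\epsilon>0$, $u(x,t)\to u_T(x_0)$ as $(x,t)\to(x_0,T)$ with $d(x,x_0)\ge\epsilon\sqrt{T-t}$.*

The examples in [RS, DPW] show that the power of $T-t$ in Theorem A(1) is optimal. We do not determine the optimal power of the logarithm, nor do we treat arbitrary analytic targets.

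### Method

Li and Wang [LW] used variations of the domain to show that almost critical maps of a weighted energy $\int G|\nabla v|^2$ can bubble only at critical points of $G$. In self-similar variables, the flow is the gradient flow of such an energy with Gaussian weight [St2]. We apply their variation along $\nabla G$. This yields an exact identity (Lemma 2.1), which contains Waldron's weighted Poincaré inequality [W2, Lemma 2.1].

Combined with Noether's conservation law, used as in [H], the identity gives Theorem B.

For Theorem A we combine it with a quantitative form of Valli's theorem [V] that harmonic spheres in $U(n)$ have energy in $8\pi\mathbb Z$. We prove this form using the loop of connections of Uhlenbeck [U] and the interpretation of energy as a degree (see [Se]). The outcome is a Łojasiewicz inequality with exponent $2$ and an explicit leading constant (Theorem 4.1). That constant determines the blow-up rate.

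## 2. Variations of the domain

Embed $N$ isometrically in a Euclidean space. Use polar coordinates $(r,\varphi)$ for $y\in\mathbb R^2$. Let $D_r$ be the disc of radius $r$, and write $\oint=\int_0^{2\pi}d\varphi$. Put $G=e^{-r^2/4}$, and let $\|\cdot\|$ and $(\cdot,\cdot)$ denote the norm and inner product of $L^2(G\,dy)$.

Call $v:\mathbb R^2\to N$ *admissible* if it is smooth with bounded first and second derivatives. Set
$$X=rv_r,\quad Y=v_\varphi,\quad\tau=\tau(v),\quad f=\tau-\tfrac12X,\quad \Phi=\tfrac12\|\nabla v\|^2,\quad\delta=\|f\|.$$
Thus $-f$ is the $L^2(G\,dy)$-gradient of $\Phi$.

**Lemma 2.1.** *For admissible $v$,*
$$\delta^2=\|\tau\|^2+\tfrac14\|Y\|^2=\|\tau\|^2-\tfrac12(\tau,X)+\tfrac18\big(\|X\|^2+\|Y\|^2\big).\tag{2.1}$$
*In particular,*
$$\|\tau\|\le\delta,\qquad\|r\nabla v\|\le4\delta.\tag{2.2}$$
*Also, for every $\rho>0$,*
$$\int_{D_\rho}(|X|^2-|Y|^2)=\int_{D_\rho}(\rho^2-r^2)\langle\tau,X\rangle.\tag{2.3}$$

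*Proof.* The tensor $S_{ij}=\langle v_i,v_j\rangle-\frac12|\nabla v|^2\delta_{ij}$ is trace free. It satisfies $\partial_iS_{ij}=\langle\tau,v_j\rangle$ and $S(y,y)=\frac12(|X|^2-|Y|^2)$.

Testing with the vector field $Gy=-2\nabla G$ gives $(\tau,X)=\frac14(\|X\|^2-\|Y\|^2)$. Inserting this in $\delta^2=\|\tau\|^2-(\tau,X)+\frac14\|X\|^2$ gives both forms of (2.1). The second form equals $\|\tau-X/4\|^2+\frac1{16}\|X\|^2+\frac18\|Y\|^2$, and (2.2) follows. Testing with $(\rho^2-r^2)y$ on $D_\rho$ gives (2.3). ∎

We will use the following Hardy inequality. Let $k\in\{1,3\}$ and $0\le\rho\le1\le r_0\le2$. If $q$ and $q'$ have polynomial growth, then
$$\int_\rho^\infty|q-q(r_0)|^2r^kG\,dr\le C\int_\rho^\infty|q'|^2\min(r^2,r^{-2})\,r^kG\,dr.\tag{2.4}$$
To prove it, integrate by parts and apply Cauchy–Schwarz. On $[\rho,r_0]$ use the primitive $\int_0^rt^kG\,dt=O(r^{k+1})$; the boundary term at $\rho$ has a favourable sign. On $[r_0,\infty)$ use the primitive $-\int_r^\infty t^kG\,dt=O(r^{k-1}G)$.

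**Lemma 2.2.** *There is $p\in N$ with $\|(1+r)(v-p)\|\le C\delta$.*

*Proof.* By (2.2), some circle $r=r_0\in[1,2]$ has $\oint|Y|^2\le C\delta^2$. Let $p$ be a value of $v$ on that circle. Apply (2.4) on each ray, and use (2.2) again. ∎

## 3. Energy quantization on a disc

In Sections 3 and 4 the target is $U(n)$, with $\langle A,B\rangle=\operatorname{Re}\operatorname{tr}(A^*B)$. Constants depend only on $n$.

We identify $X,Y,\tau,f$ with their left translates to $\mathfrak u(n)$, and put $\alpha=v^{-1}\nabla v$. Then $\tau=\operatorname{div}\alpha$ and $Gf=\operatorname{div}(G\alpha)$. Moreover,
$$r\partial_rX+\partial_\varphi Y=r^2\tau,\qquad r\partial_rY-\partial_\varphi X=-[X,Y].\tag{3.1}$$

A bar denotes the angular mean, and $X^\circ=X-\bar X$, $\tau^\circ=\tau-\bar\tau$. Define $w$, $\eta$ and $I$ by
$$\partial_\varphi w=Y-\bar Y,\quad\bar w=0,\qquad\eta(r)^2=\oint(|X|^2+|Y|^2),\qquad I(r)=\tfrac12\oint\langle w,X\rangle .$$
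Then
$$\bar X(r)=\frac1{2\pi}\int_{D_r}\tau,\qquad|\bar Y|\le C\min(\eta,\eta^2),\qquad|w|\le C\eta,\qquad|I|\le C\eta^2.\tag{3.2}$$
The quadratic bound on $\bar Y$ follows from $\oint Y=\oint(v^{-1}-v(r,0)^{-1})v_\varphi$.

**Proposition 3.1.** *There is $\varepsilon_0>0$ with the following property. Let $v:\overline{D_\rho}\to U(n)$ be smooth, and put*
$$a=\|\tau\|_{L^2(D_\rho)},\qquad b=\|r\nabla v\|_{L^2(D_\rho)},\qquad\eta=\eta(\rho).$$
*If $\rho a+\eta\le\varepsilon_0$ and $b\le\rho$, then for some $m\in8\pi\mathbb Z$,*
$$|E(v,D_\rho)-m-I(\rho)|\le\tfrac12ab+C(\rho^2a^2+\rho a\eta+\eta^3).$$

*Proof.* By scaling, assume $\rho=1$.

**Step 1: a radial gauge.** For $\theta\in\mathbb R/2\pi\mathbb Z$, consider the smooth connection $A=\frac12(1-\cos\theta)\alpha+\frac12\sin\theta\,{*\alpha}$. Its components are
$$rA_r=\tfrac12(1-\cos\theta)X-\tfrac12\sin\theta\,Y,\qquad A_\varphi=\tfrac12(1-\cos\theta)Y+\tfrac12\sin\theta\,X.$$
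By (3.1), its curvature is
$$F:=\partial_rA_\varphi-\partial_\varphi A_r+[A_r,A_\varphi]=\tfrac12\,r\sin\theta\ \tau .$$

Solve $\partial_rg=-A_rg$ along rays from the origin. This gives a smooth map $g:\overline{D_1}\times S^1\to U(n)$. After multiplying on the right by a function of $\theta$, we may assume $g=\mathrm{Id}$ at $(r,\varphi)=(1,0)$. Put
$$R_j=(\partial_jg)g^{-1},\qquad\psi=R_\theta,\qquad\sigma=A_\varphi+R_\varphi,\qquad \nabla_r=\partial_r+[A_r,\cdot\,].$$
The relations $R_r=-A_r$ and $\partial_iR_j-\partial_jR_i=[R_i,R_j]$ give
$$\nabla_r\psi=-\partial_\theta A_r,\qquad\nabla_r\sigma=F,\qquad\partial_\varphi\psi=\partial_\theta\sigma-\partial_\theta A_\varphi+[R_\varphi,\psi].\tag{3.3}$$

**Step 2: estimates for the gauge.** Let $\mu$ be the supremum of $|\psi|$ over $r=1$ and all $\varphi,\theta$. For each $\theta$,
$$\int_{D_1}|\psi|^2=\tfrac12\oint_{r=1}|\psi|^2-\int_{D_1}\langle\psi,r\nabla_r\psi\rangle .$$
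Therefore
$$\|\psi\|_{L^2(D_1)}\le\|r\partial_\theta A_r\|_{L^2(D_1)}+\sqrt\pi\,\mu.\tag{3.4}$$

On $r=1$ we have $g^{-1}\sigma g=\int_0^1g^{-1}Fg\,dr$. This formula and its $\theta$-derivative, together with (3.4) and $b\le1$, give
$$\oint|\sigma|\le Ca,\qquad\oint\big|\partial_\theta\sigma-[\psi,\sigma]\big|\le Ca(1+\mu).$$
The last equation in (3.3) can be written as
$$\partial_\varphi\psi+\partial_\theta A_\varphi=\partial_\theta\sigma-[\psi,\sigma]-[A_\varphi,\psi].$$
Since $\psi=0$ at $(r,\varphi)=(1,0)$, it follows that $\mu\le C(a+\eta)(1+\mu)$. For small $\varepsilon_0$ we conclude that, on $r=1$,
$$\mu\le C(a+\eta),\qquad\psi=-\tfrac12(\sin\theta\,\hat Y+\cos\theta\,\hat X)+O(a+\eta^2).$$
Here a hat denotes $\int_0^\varphi$.

By (3.2), $\hat X(2\pi)=O(a)$ and $\hat Y=w-w(1,0)+O(\eta^2)$. Integrating in $\theta$, and then by parts in $\varphi$, we get
$$\begin{aligned}\int_0^{2\pi}\!\!\oint_{r=1}\langle\psi,A_\varphi+\sigma\rangle\,d\theta&=-\frac\pi4\oint\big(\langle\hat Y,X\rangle-\langle\hat X,Y\rangle\big)+O(a^2+a\eta+\eta^3)\\&=-\pi I(1)+O(a^2+a\eta+\eta^3).\end{aligned}\tag{3.5}$$

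**Step 3: the energy identity.** Let $\omega=\langle R_r,[R_\varphi,R_\theta]\rangle$. By (3.3) and $\nabla_rA_\varphi=F+\partial_\varphi A_r$,
$$\partial_r\langle\psi,A_\varphi+\sigma\rangle=-\langle\partial_\theta A_r,A_\varphi+\sigma\rangle+\langle\psi,2F+\partial_\varphi A_r\rangle .$$
Integration by parts in $\varphi$ and $\theta$, using (3.3), gives
$$\iint\langle\psi,\partial_\varphi A_r\rangle\,d\varphi\,d\theta=\iint\big(\langle\sigma,\partial_\theta A_r\rangle+\langle\partial_\theta A_\varphi,A_r\rangle+\omega\big)\,d\varphi\,d\theta.$$
The terms containing $\langle\sigma,\partial_\theta A_r\rangle$ cancel. Direct calculation gives
$$\langle\partial_\theta A_\varphi,A_r\rangle-\langle\partial_\theta A_r,A_\varphi\rangle=\frac{\cos\theta-1}{4r}\,(|X|^2+|Y|^2).$$
Now integrate in $r$. Since $A_\varphi=\sigma=0$ at $r=0$,
$$\iint_{r=1}\langle\psi,A_\varphi+\sigma\rangle=-\pi E(v,D_1)+\iiint\big(2\langle\psi,F\rangle+\omega\big)\,dr\,d\varphi\,d\theta.\tag{3.6}$$

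We have $\int_0^{2\pi}\|r\partial_\theta A_r\|_{L^2(D_1)}^2\,d\theta=\pi b^2/4$. Thus (3.4) and Cauchy–Schwarz give
$$\Big|\iiint2\langle\psi,F\rangle\Big|\le a\int_0^{2\pi}|\sin\theta|\,\|\psi\|_{L^2(D_1)}\,d\theta\le\frac\pi2ab+Ca(a+\eta).\tag{3.7}$$

**Step 4: the degree.** On $r=1$ we have $\oint|R_\varphi|\le C(a+\eta)$. Hence $g=e^\zeta$ there, with
$$|\zeta|+|\partial_\theta\zeta|+\oint|\partial_\varphi\zeta|\le C(a+\eta).$$
Extend $g$ by $e^{(2-r)\zeta}$ for $1\le r\le2$, and by the identity for $r\ge2$. This changes $\iiint\omega$ by $O((a+\eta)^3)$, and it produces a Lipschitz map $S^2\times S^1\to U(n)$.

The form $\frac1{24\pi^2}\operatorname{tr}(dg\,g^{-1})^3$ has integral periods on $U(n)$, and
$$\operatorname{tr}(dg\,g^{-1})^3=-3\omega\,dr\wedge d\varphi\wedge d\theta.$$
So the integral of $\omega$ in (3.6) lies within $C(a+\eta)^3$ of $8\pi^2\mathbb Z$. Combine this with (3.5)–(3.7) and divide by $\pi$. ∎

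## 4. The weighted Łojasiewicz inequality

For admissible $v:\mathbb R^2\to U(n)$, let $p$ be as in Lemma 2.2. Define the pairs of matrices
$$J=\int\alpha\,G\,dy,\qquad M=\int\nabla v\,G\,dy .$$

**Theorem 4.1.** *There are $\delta_0,C,C_0>0$ and $\gamma\in(0,\frac1{20}]$, depending only on $n$, such that the following holds. If $0<\delta\le\delta_0$, then there is $m\in8\pi\mathbb Z$ with*
$$|\Phi-m|\le C\delta^2<1.\tag{4.1}$$
*Put*
$$\mathcal E=\delta^{2+\gamma}+\int_4^\infty(\eta^3+\eta^4)\,G\,\frac{dr}r,\qquad\Gamma=\delta^2-(\Phi-m)+C_0\mathcal E .$$
*Then*
$$\|\tau\|^2+\Big|\delta^2-\frac{|J|^2}{8\pi}\Big|+|\log\delta|\,|M-pJ|^2\le C\,\Gamma.\tag{4.2}$$
*In particular, $\Phi-m\le\delta^2+C_0\mathcal E$.*

If $\delta=0$, then $v$ is constant by (2.2), and we read all terms as zero. The coefficient $1$ in front of $\delta^2$ is sharp: the maps $v=e^{i\epsilon y_1}$ satisfy $\Phi=\delta^2$.

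*Proof.* **Step 1: proof of (4.1).** By (2.2), some $\rho\in[1,2]$ has $\eta(\rho)\le C\delta$. For this $\rho$ we have $a,b\le C\delta$ and $|\Phi-E(v,D_\rho)|\le C\delta^2$. Apply Proposition 3.1.

**Step 2: a good small radius.** We use the standard $\varepsilon$-regularity estimate ([DT]; [LW, Lemma 2.1]): a map of small energy on $D_1$ satisfies
$$\|\nabla v\|_{W^{1,2}(D_{1/2})}\le C\big(\|\nabla v\|_{L^2(D_1)}+\|\tau\|_{L^2(D_1)}\big).$$
By scaling, the trace theorem and (2.2),
$$\eta(r)\le C\delta/r\qquad(\delta^{1/5}\le r\le4).\tag{4.3}$$

Let $\epsilon\in(0,1)$ be a small constant, fixed in Step 3, and put $\gamma=\epsilon/20$. The function $H(r)=\int_{D_r}(|X|^2+|Y|^2)$ satisfies $rH'=r^2\eta^2$. If $\delta_0$ is small, there is $\rho\in[\delta^{1/5},\delta^{1/10}]$ with
$$\rho^2\eta(\rho)^2\le\epsilon\,\big(H(\rho)+\delta^{2+\gamma}\big).\tag{4.4}$$
Otherwise $H+\delta^{2+\gamma}$ would grow by a factor of at least $\delta^{-2\gamma}$ across this interval, contradicting $H(1)\le C\delta^2$.

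Fix this $\rho$. Let $a$ and $b=H(\rho)^{1/2}$ be as in Proposition 3.1. Write $\int_{\rm out}$ for integration over $r>\rho$ against $G\,dy$. By (4.3),
$$\rho\delta^2+\eta(\rho)^3+\int_\rho^\infty(\eta^3+\eta^4)\,G\,\frac{dr}r\le C\mathcal E .$$

Split $\Phi=\Phi_{\rm in}+\Phi_{\rm out}$ at radius $\rho$. Split the last expression in (2.1) in the same way, as $\delta^2=Q_{\rm in}+Q_{\rm out}$.

**Step 3: the inner region.** Since $|\Phi-E(v,D_\rho)|\le C\delta^2/\rho^2$ is small, Proposition 3.1 holds on $D_\rho$ with the same $m$ as in (4.1). Expanding $G=1-r^2/4+O(r^4)$ gives
$$\Phi_{\rm in}=E(v,D_\rho)-\tfrac18b^2+O(\rho^2\delta^2).$$
Use (4.4) to bound $\rho a\eta(\rho)$ and $|I(\rho)|(1-G(\rho))$. This yields
$$\Phi_{\rm in}-m-I(\rho)G(\rho)\le\tfrac12ab-\tfrac18b^2+C\sqrt\epsilon\,(a^2+b^2)+C\mathcal E .$$

By (2.3), $\|X\|_{L^2(D_\rho)}\le b/\sqrt2+C\rho\delta$. Hence
$$Q_{\rm in}\ge a^2+\tfrac18b^2-\tfrac1{2\sqrt2}\,ab-C\mathcal E .$$
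Now $ab\le a^2+b^2/4$ and $\frac12+\frac1{2\sqrt2}<1$. So we can fix $\epsilon$ small enough that, for some $c>0$,
$$Q_{\rm in}-\big(\Phi_{\rm in}-m-I(\rho)G(\rho)\big)\ge c(a^2+b^2)-C\mathcal E.\tag{4.5}$$

**Step 4: the outer region.** By (3.1),
$$r\partial_rw=X^\circ+O(\eta^2)\tag{4.6}$$
uniformly in $\varphi$. Together with (3.1) and (3.2), this gives
$$rI'=\tfrac12\eta^2-\pi|\bar X|^2+\tfrac12r^2\oint\langle w,\tau\rangle+O(\eta^3).$$
Multiply by $G/r$ and integrate over $r>\rho$. We obtain
$$\Phi_{\rm out}+I(\rho)G(\rho)=\int_{\rm out}\Big(\tfrac14\langle w,X\rangle-\tfrac12\langle w,\tau\rangle+\frac{|\bar X|^2}{2r^2}\Big)+O(\mathcal E).$$

Put $V=X^\circ-w$. Separating angular means, we find
$$\begin{aligned}Q_{\rm out}-\Phi_{\rm out}-I(\rho)G(\rho)={}&\int_{\rm out}\Big(|\tau^\circ|^2-\tfrac12\langle\tau^\circ,V\rangle+\tfrac18|V|^2\Big)+\tfrac18\int_{\rm out}(|Y|^2-|w|^2)\\&+\int_{\rm out}\Big(\tfrac18|\bar X|^2-\tfrac12\langle\bar\tau,\bar X\rangle\Big)+\int_{\rm out}\Big(|\bar\tau|^2-\frac{|\bar X|^2}{2r^2}\Big)+O(\mathcal E).\end{aligned}$$

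The first integrand is at least $\frac14(|\tau^\circ|^2+\frac18|V|^2)$. The second integral is nonnegative by Wirtinger's inequality. Since $\bar\tau=\bar X'/r$, the third integral equals $\frac\pi2|\bar X(\rho)|^2G(\rho)\ge0$.

For the fourth integral put $q=\bar X-\bar X(\rho)$. Integration by parts gives
$$0\le\int_\rho^\infty\Big|q'-\frac{2q}r\Big|^2G\,\frac{dr}r=\int_\rho^\infty(|q'|^2-|q|^2)\,G\,\frac{dr}r .$$
That is, $\int_{\rm out}|q|^2/r^2\le\int_{\rm out}|\bar\tau|^2$. Since $|\bar X(\rho)|\le C\rho\delta$ by (3.2),
$$\int_{\rm out}\frac{|\bar X|^2}{2r^2}\le\tfrac34\int_{\rm out}|\bar\tau|^2+C\rho^2|\log\rho|\,\delta^2 .$$

Add these estimates to (4.5). For a suitable $C_0$ we obtain
$$\|\tau\|^2+b^2+\int_{\rm out}|V|^2+\int_{\rm out}(|Y|^2-|w|^2)+\mathcal E\le C\Gamma.\tag{4.7}$$

**Step 5: the second term of (4.2).** We have $\int fy_i\,G\,dy=-J_i$ and $\|y_i\|^2=8\pi$. Hence
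$$\delta^2-\frac{|J|^2}{8\pi}=\min_l\|f-l\|^2\le2\|\tau\|^2+\tfrac12\min_l\|X-l\|^2,$$
where $l$ ranges over linear functions of $y$.

Let $w_1$ be the part of $w$ with angular frequencies $\pm1$, and take $l=r\,w_1(1,\varphi)$. By (4.3), the disc $D_\rho$ contributes at most $2b^2+C\rho^4\delta^2$ to $\|X-l\|^2$. Outside it, write
$$X-l=\bar X+V+(w-w_1)+(w_1-l).$$
The term $V$ is controlled by (4.7). The others are estimated as follows.

* By (2.4) with $k=1$, and $|\bar X(1)|\le C\|\tau\|$, we have $\int_{\rm out}|\bar X|^2\le C\|\tau\|^2$.
* By Fourier series, $3\oint|w-w_1|^2\le\oint(|Y|^2-|w|^2)$.
* By (4.6), $r^2\partial_r(w_1/r)$ is the frequency $\pm1$ part of $V$, up to $O(\eta^2)$. So (2.4) with $k=3$ gives $\int_{\rm out}|w_1-l|^2\le C\int_{\rm out}|V|^2+C\mathcal E$.

Thus $\|X-l\|^2\le C\Gamma$ by (4.7).

**Step 6: the third term of (4.2).** Since $\nabla v=v\alpha$, we have $M-pJ=\int(v-p)\alpha\,G\,dy$. Let $r\in[\delta^{1/10},\delta^{1/20}]$. Lemma 2.2 and (2.2) give
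$$M-pJ=\int_{D_r}(v-p)\alpha\,dy+O(\delta^2/r).$$
By the divergence theorem,
$$\int_{D_r}(v-p)\alpha\,dy=\oint(v-pX)\,y+p\int_{D_r}\tau\,y\,dy .$$
The last term is $O(r^2\delta)$. Moreover, $\partial_\varphi(v-pw)=(v-p)Y+p\bar Y$, and constants are orthogonal to $y$ on circles. Therefore
$$|M-pJ|\le Cr\oint|V|+Cr\oint|v-p||Y|+C\delta^{11/10}.$$

Average this inequality against $dr/r$ over $[\delta^{1/10},\delta^{1/20}]$. That interval has measure $|\log\delta|/20$ and lies in the outer region. The middle term contributes $O(\delta^{19/10})$, by Lemma 2.2 and (2.2). Cauchy–Schwarz gives
$$|M-pJ|\le C|\log\delta|^{-1/2}\Big(\int_{\rm out}|V|^2\Big)^{1/2}+C\delta^{11/10}.$$
Now (4.7) completes the proof. ∎

## 5. Self-similar variables and the proof of Theorem B

For now $N$ is any closed manifold. Constants may depend on the solution.

Choose conformal coordinates centred at $x_0$, translate $T$ to $0$, and rescale. Then $u$ is smooth on $(\overline{D_1}\times[-1,0])\setminus\{(0,0)\}$ and satisfies
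$$u_t=\beta(x)\,\tau(u),\qquad|\beta-1|\le|x|/2,$$
where $\beta$ is smooth and $\tau$ is the Euclidean tension field.

Put $e=\frac12|\nabla u|^2$. For a spatial cutoff $\chi$ we have the local energy identity
$$\frac d{dt}\int\chi e=-\int\chi\beta^{-1}|u_t|^2-\int\langle u_t,\nabla\chi\cdot\nabla u\rangle.\tag{5.1}$$
It shows that $e(t)\,dx$ converges weakly to $e(0)\,dx$ plus an atom of mass $m_0$ at the origin.

We also use the Bochner inequalities
$$(\partial_t-\beta\Delta)(\beta e)\le C(1+e)\,\beta e,\qquad(\partial_t-\beta\Delta)|u_t|^2\le Ce\,|u_t|^2.\tag{5.2}$$
Finally, we use parabolic $\varepsilon$-regularity ([St1]; [SW, Theorem 3.4]): if the energy on each time slice of a cylinder is at most $\varepsilon\le\varepsilon_N$, then each derivative of $u$ is $O(\sqrt\varepsilon)$ on smaller cylinders with the same top time.

**Lemma 5.1.** *As $r\to0$, all derivatives of positive order of $u(rx,r^2t)$ tend to zero locally uniformly on $(\mathbb R^2\setminus\{0\})\times(-\infty,0]$.*

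*Proof.* On a fixed annulus, the energy of the rescaled map at time $0$ tends to zero, because $u(\cdot,0)$ has finite energy. On a fixed time interval, its dissipation $\iint|u_t|^2$ also tends to zero. By (5.1), the energy on annuli tends to zero uniformly on bounded time intervals. Apply $\varepsilon$-regularity. ∎

Choose a smooth map $\Pi:\mathbb R^2\to D_1$ with bounded derivatives which is the identity on $D_{1/2}$ and maps the complement of $D_{1/2}$ into itself. Define the admissible maps
$$v(y,s)=u\big(\Pi(e^{-s/2}y),-e^{-s}\big).$$
All quantities from Section 2 now depend on $s$, which we take large.

We have $v_s=f+\mathcal R$, where $\mathcal R=(\beta(e^{-s/2}y)-1)\tau(v)$ for $|y|\le s$. By Lemma 5.1, $\nabla v$ and $\mathcal R$ are uniformly bounded on $|y|\ge1$. Using (2.2) and the Gaussian tail, we get
$$\|\mathcal R\|\le e^{-s/4}\delta+e^{-2s}.\tag{5.3}$$
Since $\Phi'=-(f,v_s)$, it follows that
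$$|\Phi'+\delta^2|\le2e^{-s/4}\delta^2+e^{-3s}.\tag{5.4}$$
Thus $\Phi$ has a limit $m$. The function $P=\Phi-m+e^{-3s}$ decreases to zero and satisfies
$$P'\le-(1-2e^{-s/4})(\delta^2+e^{-3s}),\qquad\int_s^\infty\delta^2\le2P(s).\tag{5.5}$$

**Proof of Theorem B.** Since $N$ is homogeneous, there are Killing fields $K_1,\dots,K_d$ spanning every tangent space. Hence there are smooth vector fields $Z_j$ such that
$$\xi=\sum_j\langle\xi,K_j(z)\rangle Z_j(z)\qquad(\xi\in T_zN).$$
The Killing equation gives $\operatorname{div}(G\langle\nabla v,K_j(v)\rangle)=G\langle f,K_j(v)\rangle$. Therefore $(f,K_j(v))=0$. With $p$ from Lemma 2.2,
$$\Big|\int f\,G\,dy\Big|=\Big|\sum_j\int\langle f,K_j(v)\rangle\big(Z_j(v)-Z_j(p)\big)G\,dy\Big|\le C\delta^2 .$$

By (5.3) and (5.5), the mean $\frac1{4\pi}\int v\,G\,dy$ has an integrable $s$-derivative. It therefore converges to some $p_\infty$. By Lemma 5.1, $\nabla v\to0$ locally uniformly away from the origin. Since $v$ is bounded, $v\to p_\infty$ uniformly on the unit circle.

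This says that $u(x,-|x|^2)\to p_\infty$ as $x\to0$. By Lemma 5.1 again, the oscillation of $u(x,\cdot)$ on $[-K|x|^2,0]$ tends to zero for each fixed $K$. This proves Theorem B. ∎

## 6. Proof of Theorem A

**Proposition 6.1.** *If $N$ is locally symmetric, then for $t_0<0$ near $0$,*
$$|\nabla u|\le C\quad\text{on }\{|x|\ge4\sqrt{|t|}\}\setminus\{(0,0)\},\tag{6.1}$$
$$\int_{t_0}^0\frac1{|t|}\int_{D_{8\sqrt{|t|}}}|u_t|^2\,dx\,dt<\infty,\tag{6.2}$$
$$\int_{t_0}^0\int_{D_{8\sqrt{|t|}}}|u_t|^2\,dx\,dt\le\frac{C|t_0|}{|\log|t_0||}.\tag{6.3}$$

*Proof.* **Step 0: reduction to $U(n)$.** Lift $u$ to the universal cover of $N$. This cover is a Riemannian product of a nonpositively curved space and irreducible symmetric spaces of compact type. Each component of the lift solves the flow, and it suffices to prove the estimates for each component.

For the nonpositively curved component, the Bochner inequalities become $(\partial_t-\beta\Delta)(\beta e)\le C\beta e$ and $(\partial_t-\beta\Delta)|u_t|^2\le0$. The parabolic mean value inequality then bounds $|\nabla u|$ and $|u_t|$, which implies (6.1)–(6.3).

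For a compact irreducible factor, use the Cartan map $z\mapsto\operatorname{Ad}(s_z)\in O(\mathfrak g)\subset U(n)$. Here $s_z$ is the geodesic symmetry at $z$, and $\mathfrak g$ is the Lie algebra of the isometry group. This map is nonconstant, equivariant and totally geodesic. By irreducibility it is a homothetic immersion. Composition with it preserves the flow and multiplies $|\nabla u|$ and $|u_t|$ by a constant. So we may assume $N=U(n)$.

**Step 1: a first power gain.** By (5.5), $\liminf\delta=0$. So (4.1) gives $m\in8\pi\mathbb Z$. For large $s$ we then have $|\Phi-m|\le C\delta^2$: this is (4.1) if $\delta\le\delta_0$, and is trivial otherwise. By (5.5), $P'\le-\kappa P$ for some $\kappa\in(0,1)$. Thus
$$P\le Ce^{-\kappa s}.$$

Let $|x|=4\sqrt{|t|}$ and $t=-e^{-s}$. On $D_{\sqrt{|t|}}(x)\times[2t,t]$ we have $e\le C/|t|$, by Lemma 5.1. The mean value inequality for (5.2), together with (2.2) and (5.5), gives
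$$|x|^2e(x,t)\le C\int_{s-1}^s\delta^2\le CP(s-1).\tag{6.4}$$

Let $\Omega=\{4\sqrt{|t|}\le|x|\le r_1,\ t<0\}$. For small $r_1$, Lemma 5.1 shows that the coefficient $C(1+e)$ in (5.2) is at most $2/|x|^2$ on $\Omega$. Put $k=2-2\kappa$ and
$$B=|x|^{-k}\big(1+8t/|x|^2\big).$$
On $\Omega$ we have $\frac12|x|^{-k}\le B\le|x|^{-k}$, and
$$(\partial_t-\beta\Delta)B\ge(8-\beta k^2)|x|^{-k-2}\ge2B/|x|^2 .$$
By (6.4) and smoothness at $|x|=r_1$, we have $\beta e\le CB$ on the parabolic boundary of $\Omega$. Apply the comparison principle on $\Omega\cap\{t\le t_1\}$ and let $t_1\uparrow0$. This gives
$$e\le C|x|^{2\kappa-2}\quad\text{on }\Omega.\tag{6.5}$$

Consequently $\eta(r)\le Ce^{-\kappa s/4}$ for $4\le r\le s$. For $r\ge s$ we have $\eta(r)\le Cr$. Put $\nu=\kappa\gamma/2$. Using (2.2), we conclude that
$$\mathcal E\le Ce^{-\nu s}\delta^2+Ce^{-3s}\quad\text{at times when }\delta^2=O(e^{-\kappa s}).\tag{6.6}$$

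**Step 2: the sharp power.** We claim that, for some $c>0$ and all large $s$,
$$P+c\|\tau\|^2\le(1+Ce^{-\nu s})\,\delta^2+Ce^{-3s}.$$
If $\delta^2\ge2P$, this follows from (2.2). Otherwise $\delta^2\le Ce^{-\kappa s}$, and it follows from Theorem 4.1 and (6.6).

Inserting the claim in (5.5) gives
$$(e^sP)'+\tfrac c2\,e^s\|\tau\|^2\le Ce^{-\nu s}\,e^sP+Ce^{-2s}.$$
By Gronwall's inequality,
$$P\le Ce^{-s},\qquad\int^\infty e^s\|\tau\|^2\,ds<\infty.\tag{6.7}$$
A change of variables gives
$$\int_{D_{8\sqrt{|t|}}}|u_t|^2\,dx\le Ce^s\|\tau\|^2,\qquad ds=dt/|t|.\tag{6.8}$$
So (6.2) follows.

By (6.4) and (6.7), $e$ is bounded on the parabolic boundary of $\Omega$. We have
$$(\partial_t-\beta\Delta)(1-|x|^\kappa)=\beta\kappa^2|x|^{\kappa-2}.$$
After decreasing $r_1$, this exceeds $C(1+e)$ on $\Omega$, by (6.5). Comparing $\beta e$ with a multiple of $1-|x|^\kappa$ proves (6.1).

**Step 3: the logarithmic gain.** We subtract from $P$ the energy $L=|M|^2/8\pi$ of the linear part of $v$.

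Since $M=\frac12\int v\,y\,G\,dy$, Lemma 2.2 gives $|M|\le C\delta$. Also $|M'|\le C(\delta+\|\mathcal R\|)$. By (5.5) and (6.7),
$$|M(s)|\le\int_s^{s+1}(|M|+|M'|)\le Ce^{-s/2}.$$
In the left-translated notation, $v_s=vf+\mathcal R$. Using $\int f\,y\,G\,dy=-J$ and Lemma 2.2, we obtain
$$M'=-\tfrac12\,pJ+O(\delta^2+\|\mathcal R\|).\tag{6.9}$$

We claim that $U=P-L$ satisfies, for some $c>0$,
$$U'+U+c\big(|U|+\|\tau\|^2\big)\le Ce^{-s}/s.\tag{6.10}$$
Fix a large constant $K_0$, and consider two cases.

Suppose first that $\delta^2\ge K_0e^{-s}$. Then $|U|\le\delta^2$ and
$$U'+U\le-\tfrac12\delta^2+Ce^{-s/2}\delta+Ce^{-s}\le-\tfrac14\delta^2 .$$
With (2.2), this gives (6.10).

Suppose next that $\delta^2<K_0e^{-s}$. Then $|\log\delta|\ge s/4$, and (4.2) gives $|M-pJ|\le C\sqrt{\Gamma/s}$. By (5.4) and (6.6),
$$P'+P=-\Gamma+O(e^{-(1+\nu)s}).$$
By (6.9),
$$|L'+L|\le Ce^{-s/2}\sqrt{\Gamma/s}+Ce^{-5s/4}\le\tfrac12\Gamma+Ce^{-s}/s .$$
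Hence $U'+U\le-\frac12\Gamma+Ce^{-s}/s$. On the other hand,
$$U=\Big(\delta^2-\frac{|J|^2}{8\pi}\Big)+\frac{|pJ|^2-|M|^2}{8\pi}-\Gamma+O(e^{-(1+\nu)s}).$$
So (4.2) gives $|U|+\|\tau\|^2\le C\Gamma+Ce^{-s}/s$. This proves (6.10) in the second case.

The function $z=e^sU$ is bounded, and (6.10) reads
$$z'+c|z|+c\,e^s\|\tau\|^2\le C/s .$$
Integrating $z'+cz\le C/s$ forwards gives $z\le C/s$. Integrating $(e^{-cs}z)'\le Ce^{-cs}/s$ from $s$ to $\infty$ gives $z\ge-C/s$. Therefore
$$\int_s^{s+1}e^{s'}\|\tau\|^2\,ds'\le C/s .$$
Summing over unit intervals gives $\int_s^\infty\|\tau\|^2\le Ce^{-s}/s$. By (6.8), this implies (6.3). ∎

We now return to the original target $N$.

**Proof of Theorem A(2) and (3).** Let $\zeta(x,t)=\chi_1(x/\sqrt{|t|})\chi_2(x)$. Here $\chi_1$ is a cutoff that vanishes on $D_4$ and equals $1$ outside $D_8$, and $\chi_2\in C_c^\infty(D_1)$ is a cutoff equal to $1$ on $D_{1/2}$. Put
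$$W(t)=\int\zeta\beta^{-1}|u_t|^2\,dx .$$
By (5.2) and (6.1), for $t$ near $0$,
$$W'\le\int(\beta^{-1}\zeta_t+\Delta\zeta)|u_t|^2+CW\le CW+C+\frac C{|t|}\int_{D_{8\sqrt{|t|}}}|u_t|^2 .$$
By (6.2) and Gronwall's inequality, $W$ is bounded. Together with (6.3), this proves (3).

By (6.1), $u(\cdot,0)$ has bounded gradient on the punctured disc. It therefore extends to a Lipschitz map. Fatou's lemma and the bound on $W$ show that its tension field is in $L^2(D_{1/2}\setminus\{0\})$. Since the gradient is bounded, the same holds for $\Delta u(\cdot,0)$, and the distributional Laplacian has no part supported at the origin. Elliptic regularity gives $u(\cdot,0)\in W^{2,2}$ near $0$. ∎

**Proof of Theorem A(1).** Fix $K$ and put $d=K|t_0|/\sqrt{|\log|t_0||}$. Let $\chi$ be a cutoff supported in $D_d$, equal to $1$ near $0$, with $|\nabla\chi|\le C/d$. Integrate (5.1) from $t_0$ to $0$ and use the energy bound. As $t_0\to0$,
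$$E(u(t_0),D_d)\ge m_0-\frac Cd\int_{t_0}^0\|u_t\|_{L^2(D_d)}\,dt .$$

Split the last integral at $t=-d^2$. By Cauchy–Schwarz,
$$\frac1d\int_{-d^2}^0\|u_t\|_{L^2(D_d)}\,dt\le\Big(\int_{-d^2}^0\int_{D_1}|u_t|^2\Big)^{1/2}\longrightarrow0 .$$
For $t\le-d^2$ we have $D_d\subset D_{\sqrt{|t|}}$. So (6.3) gives
$$\frac1d\int_{t_0}^{-d^2}\|u_t\|_{L^2(D_d)}\,dt\le\frac{C|t_0|}{d\sqrt{|\log|t_0||}}=\frac CK .$$
Coordinate distance and geodesic distance are comparable, so this proves the first assertion.

It follows that
$$\limsup_{t\to T}E\big(u(t),B_R(x_0)\setminus B_{K\ell(t)}(x_0)\big)\le E(u_T,B_R(x_0))+C/K .$$
The right side is less than $\varepsilon$ if $R$ is small and $K$ is large. Then $\lambda_{\varepsilon,R}(t)\le2K\ell(t)$ for all $t$ near $T$. ∎

## References

[AHM] S. Angenent, J. Hulshof, H. Matano, *The radius of vanishing bubbles in equivariant harmonic map flow from $D^2$ to $S^2$*, SIAM J. Math. Anal. 41 (2009).

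[DPW] J. Dávila, M. del Pino, J. Wei, *Singularity formation for the two-dimensional harmonic map flow into $S^2$*, Invent. Math. 219 (2020).

[DT] W. Ding, G. Tian, *Energy identity for a class of approximate harmonic maps from surfaces*, Comm. Anal. Geom. 3 (1995).

[H] F. Hélein, *Regularity of weakly harmonic maps from a surface into a manifold with symmetries*, Manuscripta Math. 70 (1991).

[HLS] Y. He, Z. Li, C. Song, *Refined analysis on finite-time singularities of almost-holomorphic harmonic map flow*, arXiv:2610.34132.

[LW] Y. Li, Y. Wang, *Bubbling location for F-harmonic maps and inhomogeneous Landau–Lifshitz equations*, arXiv, April 2005.

[RS] P. Raphaël, R. Schweyer, *Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow*, Comm. Pure Appl. Math. 66 (2013).

[RWW] M. Rupflin, A. Waldron, S. Woodward, *Topping's conjecture for solutions of harmonic map flow with isolated bubbles*, arXiv:2610.13746.

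[Se] G. Segal, *Loop groups and harmonic maps*, in Advances in Homotopy Theory, Cambridge Univ. Press, 1989.

[St1] M. Struwe, *On the evolution of harmonic mappings of Riemannian surfaces*, Comment. Math. Helv. 60 (1985).

[St2] M. Struwe, *On the evolution of harmonic maps in higher dimensions*, J. Differential Geom. 28 (1988).

[SW] C. Song, A. Waldron, *Harmonic map flow for almost-holomorphic maps*, arXiv:2009.07242.

[T] P. Topping, *Winding behaviour of finite-time singularities of the harmonic map heat flow*, Math. Z. 247 (2004).

[U] K. Uhlenbeck, *Harmonic maps into Lie groups (classical solutions of the chiral model)*, J. Differential Geom. 30 (1989).

[V] G. Valli, *On the energy spectrum of harmonic 2-spheres in unitary groups*, Topology 27 (1988).

[W1] A. Waldron, *Strict type-II blowup in harmonic map flow*, arXiv:2112.14255.

[W2] A. Waldron, *Weighted Łojasiewicz inequalities and regularity of harmonic map flow*, arXiv:2504.07054.
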